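# A Central Limit Theorem for Shortest Cycle Covers and Regular Factors of Random Points

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L_n$ be the least total length of a simple $k$-regular graph whose vertices are $n$ independent uniform points in $[0,1]^d$. For $k=2$ this is the shortest cycle cover, the classical relaxation of the travelling salesman problem. We prove that for every $d\ge3$ and $k\ge2$,
$$n^{1/d-1/2}\,(L_n-\mathbb EL_n)\rightsquigarrow N(0,\tau^2),\qquad 0<\tau<\infty,$$
with convergence of the variance. The proof needs no stabilization estimate. We show that the optimal graphs for two different boundary conditions differ, in the infinite-volume limit, along at most one infinite alternating trail. In three or more dimensions, a single trail is too cheap to switch for it to affect the fluctuations.

## 1 Introduction

The first-order behavior of optimization problems on random points is well understood. Beardwood, Halton and Hammersley (1959) proved a law of large numbers for the shortest tour, and subadditivity extends it to a large class of Euclidean functionals (Steele, 1981; Yukich, 1998). This class contains the shortest cycle cover, or 2-factor, which is obtained from the travelling salesman problem by dropping connectivity. Frieze and Pegden (2017) showed that its limiting constant is strictly smaller than that of the tour.

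Much less is known about fluctuations. Central limit theorems for such functionals have been sought for decades (Steele, 1993; Chatterjee, 2014; Cao, 2021). The main success is the minimal spanning tree (Alexander, 1996; Kesten and Lee, 1996; Chatterjee and Sen, 2017), where a greedy algorithm controls the effect of each point. General theorems such as that of Penrose and Yukich (2001) assume that this effect is determined locally. No such property is known for a cycle cover, where moving one point can switch a long alternating cycle.

We settle the central limit problem for the shortest cycle cover, and for the shortest $k$-regular spanning graph with any $k\ge2$, in all dimensions $d\ge3$. The main difficulty is to exclude two competing global arrangements of the edges. If they existed, the optimum could behave like the minimum of two Gaussian variables. Our results are as follows.

- The optimal length is asymptotically normal, and its variance is asymptotic to a positive multiple of $n^{1-2/d}$.
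- Up to a constant and a negligible error, it equals the sum of the optimal lengths in large disjoint blocks.
- In any local limit, the global optimum and the blockwise optimum differ along at most one alternating trail.

To our knowledge, no limit law was previously known for any of these values of $d$ and $k$. The closest results concern other costs. Feng and Mordant (2026) and Feng (2026a) study the fluctuations of the quadratic transport cost on the torus, and Mordant (2026) proves a central limit theorem for assignment with independent costs. D'Achille, Mattesini and Trevisan (2026) obtain concentration estimates for Euclidean problems, and Feng (2026b) obtains sharp variance bounds for Euclidean perfect matching.

Several of our ideas come from the theory of disordered systems. Superimposing two ground states goes back to Newman and Stein (2001), who showed that two ground states of the planar spin glass differ by at most one domain wall. Krishnan and Ray (2024) used superposition to prove a central limit theorem for the lattice monomer–dimer model. Their argument creates unmatched vertices, which exact degree constraints forbid. Our comparison of a boundary cost with a bulk fluctuation follows Imry and Ma (1975) and Aizenman and Wehr (1990). Recovering a local quantity from statistics on large scales is in the spirit of the rigidity of Ghosh and Peres (2017).

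Section 2 states the limit theorem and the block approximation behind it. Section 3 describes how the optimum depends on boundary conditions. Section 4 contains the proofs.

Throughout, $d\ge3$ and $k\ge2$ are fixed, and $q=4k+2$. Constants $C,c>0$ depend only on $d$ and $k$ unless stated otherwise. Point sets are multisets, coincident points are distinct vertices, and $Z+x$ is $Z$ with $x$ added. A *$k$-factor* of $V$ is a simple $k$-regular graph with vertex set $V$. We write $\operatorname{len}(H)$ for the total Euclidean length of a graph, $\triangle$ for symmetric difference, and $\mathcal W_2$ for the quadratic Wasserstein distance between laws. Poisson processes have unit intensity unless stated otherwise.

## 2 Fluctuations of the Shortest Factor

Let $L_n$ be the least length of a $k$-factor of $n$ independent uniform points in $[0,1]^d$. Here $n>k$, and $kn$ is even.

**Theorem 2.1.** *There is a constant $\tau=\tau(d,k)\in(0,\infty)$ such that*
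$$n^{1/d-1/2}(L_n-\mathbb EL_n)\rightsquigarrow N(0,\tau^2)\qquad\text{and}\qquad n^{2/d-1}\operatorname{Var}L_n\to\tau^2 .$$

The proof gives neither a rate of convergence nor a closed form for $\tau$. It does not cover the plane or the travelling salesman tour itself.

It is convenient to rescale to unit density. For a cube $Q$ and a configuration $Z$, let $F_Q(Z)$ be the least length of a $k$-factor of $Z\cap Q$. We set $F_Q(Z)=0$ if $|Z\cap Q|\le k$. Otherwise, if $k|Z\cap Q|$ is odd, we first add the lower corner of $Q$ as a vertex.

Divide $\Lambda=[0,m\ell]^d$ into $m^d$ *blocks* $B$ of side $\ell$, and put
$$S=\sum_BF_B,\qquad G=F_\Lambda-S .$$

**Theorem 2.2.** *If $X$ is a Poisson process on $\Lambda$, then*
$$\lim_{\ell\to\infty}\ \sup_{m\ge1}\ \frac{\operatorname{Var}G(X)}{|\Lambda|}=0 .$$

The summands of $S(X)$ are independent, so this result accounts for the Gaussian limit. It does not follow from the usual patching estimates. These bound the error by order $\ell^{d-1}$ per block, whereas a block fluctuates on the smaller scale $\ell^{d/2}$.

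## 3 Analysis of Boundary Effects

### 3.1 Alternating trails

Fix any sequence $(m_j,\ell_j)$ with $\ell_j\to\infty$, and let $X$ be a Poisson process on the corresponding cube $\Lambda$. Let $M_j$ be the optimal factor for $F_\Lambda$, and let $M_j'$ be the union of the optimal factors of the blocks. They are almost surely unique, because distinct sets of edges almost surely have distinct lengths.

Give the points independent uniform labels. Translate the picture by $-U$, where $U$ is independent and uniform on $\Lambda\cap\mathbb Z^d$, and mark each point with the positions of its neighbors in both graphs. By Lemma 4.1(a) below, the expected length of the edges at the points of $[0,1)^d$ is bounded. The marked point processes are therefore tight. We call any subsequential weak limit $(X,M,M')$ a *limit pair*.

The distance from the origin to the block boundaries tends to infinity in probability. Hence a limit pair has the following properties.

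- **(P1)** It is stationary under $\mathbb Z^d$, the process $X$ is Poisson on $\mathbb R^d$, and $M,M'$ are $k$-factors of $X$.
- **(P2)** The expected number of edges of $M\cup M'$ with exactly one endpoint in $[0,R)^d$ is at most $CR^{d-1}$ for integers $R\ge1$.
- **(P3)** Neither $M$ nor $M'$ can be turned into a shorter $k$-factor by changing finitely many edges.

For (P2), note that an edge of length $r$ has at most $C(r+1)R^{d-1}$ integer translates with exactly one endpoint in the cube. For (P3), a strict improvement in the limit would also improve the approximating factors.

Each vertex has equally many edges in $M\setminus M'$ and in $M'\setminus M$. Pair these edges in increasing order of the labels of their other endpoints, and call each pair a *passage*. Linking passages along their common edges splits $M\triangle M'$ into alternating *trails*. For a finite set $\mathcal C\subset M\triangle M'$, write
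$$w(\mathcal C)=\operatorname{len}(\mathcal C\cap M')-\operatorname{len}(\mathcal C\cap M).$$
By (P3), a closed trail would have $w=0$, and this has probability zero. So all trails are infinite in both directions.

**Theorem 3.1.** *In any limit pair there is almost surely at most one trail.*

The reason is as follows. If there were two trails, long stretches of trails could be joined into loops using boundedly many short jumps. Optimality bounds $w$ on all such loops. These bounds, at infinitely many scales, would determine the position of a point from the rest of the configuration. But a point can be moved slightly without changing either factor.

A single trail may still visit a positive fraction of the points. However, all of its visits to a large cube can be switched at once by cutting it in two places.

**Corollary 3.2.** *In any limit pair, with probability tending to one as the integer $R\to\infty$, there is a $k$-factor $H$ of $X$ such that:*

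1. *$H$ differs from $M$ in finitely many edges, and this change adds less than $CR$ to the length;*
2. *fewer than $R^{d-1/2}$ points of $[0,R)^d$ have different neighbors in $H$ and in $M'$.*

### 3.2 Smoothed gradients

We do not prove that $M=M'$. It suffices that they agree after averaging over a small amount of noise.

Fix $\sigma\in(0,1]$. For a block $B$, let $\pi_B:\mathbb R^d\to B$ be the $1$-Lipschitz folding map given by repeated reflection in its faces. Given a configuration $Y$ in $\Lambda$, replace each $y\in Y\cap B$ by $\pi_B(y+\sigma g_y)$, where the $g_y$ are independent standard Gaussian vectors. Call the result $Y_\sigma$, and put
$$\bar G(Y)=\mathbb E\,[\,G(Y_\sigma)\mid Y\,].$$
The reflected Gaussian kernel preserves the uniform law on $B$. Hence $Y_\sigma$ is Poisson whenever $Y$ is.

**Proposition 3.3.** *For fixed $\sigma$ and a Poisson process $Y$ on $\Lambda$,*
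$$\lim_{\ell\to\infty}\ \sup_{m\ge1}\ \frac1{|\Lambda|}\,\mathbb E\sum_{y\in Y}|\nabla_y\bar G(Y)|^2=0 .$$

If this failed, a displacement of the points in a cube of side $R$, too small to be detected through the noise, would favor $M'$ over $M$ by nearly $R^{d/2}$. By Corollary 3.2, the switch from $M$ to $M'$ costs only order $R$. This comparison is the main use of the assumption $d\ge3$.

## 4 Proofs

Theorems 2.1 and 2.2 are derived from Proposition 3.3 in Section 4.1. The results of Section 3 are proved in Section 4.2, without using those two theorems. The lemmas are stated where they are needed and proved in Section 4.3.

We use two standard facts about a Poisson process $X$ with intensity measure $\lambda$ (Last and Penrose, 2018, Chapters 4 and 18). The Mecke formula states that, with the sum over tuples of distinct points,
$$\mathbb E\sum_{x_1,\dots,x_r\in X}h(X,x_1,\dots,x_r)=\int\mathbb E\,h(X+x_1+\dots+x_r,x_1,\dots,x_r)\,d\lambda^r .$$
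The Poincaré inequality states that $\operatorname{Var}h(X)\le\int\mathbb E|h(X+x)-h(X)|^2\,d\lambda(x)$.

### 4.1 Proofs of asymptotic distributions

We need some deterministic bounds and a coupling.

**Lemma 4.1.** *Let $Z,Z'$ be configurations in a cube $Q$.*

*(a) We have $F_Q(Z)\le C\operatorname{diam}(Q)\,|Z|^{1-1/d}$, and $F_Q$ is $k$-Lipschitz in the position of each point.*

*(b) Suppose that $Z\triangle Z'$ consists of exactly two points. If a set $A\subset Q$ contains both of them and $q$ points common to $Z$ and $Z'$, then $|F_Q(Z)-F_Q(Z')|\le C\operatorname{diam}A$.*

*(c) If $|Z\triangle Z'|\le2$, then $|F_Q(Z)-F_Q(Z')|\le C\operatorname{diam}Q$.*

**Lemma 4.2.** *Let $|\Lambda|=n\ge q$, and let $X_i$ consist of $i$ independent uniform points in $\Lambda$. For $n\le i\le2n$,*
$$\mathcal W_2\big(F_\Lambda(X_i),F_\Lambda(X_{i+2})\big)\le C .$$

**Proof of Theorem 2.2.** Let $Y$ be Poisson and take $X=Y_\sigma$. The Gaussian Poincaré inequality and Lemma 4.1(a) give
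$$\operatorname{Var}G(X)\le4k^2\sigma^2|\Lambda|+\operatorname{Var}\bar G(Y).\tag{4.1}$$
When $k$ is odd, adding one point changes the parity and may be expensive. We therefore generate $Y$ in a way that changes points in pairs.

*A Poincaré inequality for pairs.* Order the points of $\Lambda$ as follows. Traverse the blocks along a Hamiltonian path of adjacent blocks. Divide each block into $\lfloor\ell\rfloor^d$ equal cells, and traverse these along a Hamiltonian path. Within a cell, order by the first coordinate.

Let $\Pi$ be a Poisson process of intensity two whose points carry independent fair bits. Let $Y$ consist of the points whose bit differs from that of their predecessor, the first bit being compared with zero. Given $\Pi$, the points are kept independently with probability $1/2$, so $Y$ is Poisson.

For $x\in\Lambda$, let $x^+$ be the next point of $\Pi$. Inserting $x$ into $\Pi$ with a fair bit either leaves $Y$ unchanged or, with probability $1/2$, changes it to
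$$Y^x=(Y\triangle\{x^+\})+x .$$
If there is no next point, then $Y^x=Y+x$. Note that $Y\triangle\{x^+\}$ is again Poisson, because its law given $\Pi$ is that of $Y$. The Poincaré inequality for the marked process gives
$$\operatorname{Var}\bar G(Y)\le\int_\Lambda\mathbb ED_x^2\,dx,\qquad D_x=\bar G(Y^x)-\bar G(Y).\tag{4.2}$$
In bounding $D_x$, we use the same Gaussian vectors for the common points.

Let $t_x$ be the volume lying between $x$ and $x^+$ in the order. It is dominated by an exponential variable of rate two. Let $\rho_Q$ be the distance from $x$ to the $(q+1)$st nearest point of $Y\cap Q$, or $\operatorname{diam}Q$ if there is no such point. For $Q=\Lambda$, and for the block $Q=B$ containing $x$, all moments of $\rho_Q$ are bounded uniformly. Call $x$ *regular* if $x^+\in B$.

*Irregular points.* If $x^+$ lies in another block, then $|x-x^+|\le C\ell(1+t_x)$. Lemma 4.1 gives $|D_x|\le C(\ell(1+t_x)+\rho_\Lambda)$. This case has probability at most $e^{-2a}$, where $a$ is the volume of the part of $B$ after $x$. By the Cauchy–Schwarz inequality, it contributes at most $C\ell^2$ per block to (4.2).

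If $x^+$ does not exist, then $|D_x|\le Cm\ell$, and the set of such $x$ has expected volume at most $1/2$. The total contribution of irregular points is thus at most
$$C(m^d\ell^2+m^2\ell^2)\le C\ell^{2-d}|\Lambda| .$$

*Regular points.* Here $|x-x^+|\le C(1+t_x)$, and Lemma 4.1 gives
$$|D_x|\le C(1+t_x+\rho_B+\rho_\Lambda).\tag{4.3}$$
Take $x$ uniform in $\Lambda$, and let $Q_x$ be the cube of side $K$ centered at $x$. With probability tending to one as $\ell\to\infty$ and then $K\to\infty$, this cube lies inside a block and contains $x^+$ and at least $q+1$ points of $Y$.

For a configuration $Z$, let $\operatorname{osc}(Z)$ be the oscillation of $\bar G$ as the points of $Z\cap Q_x$ move freely in $Q_x$. Condition on $x$, on $Y\setminus Q_x$, and on the number $r$ of points of $Y$ in $Q_x$. Then $\bar G$ is a function on $Q_x^r$ that is $2k$-Lipschitz in each point. By Proposition 3.3, for fixed $K$ the norm of its gradient in $L^2(Q_x^r)$ tends to zero in probability. Equi-Lipschitz functions on a fixed cube whose gradients tend to zero in $L^2$ have oscillations tending to zero. Since $r$ is tight, $\operatorname{osc}(Y)\to0$ in probability.

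Also $\operatorname{osc}(Y^x)\to0$ in probability. Indeed, the oscillation is unchanged if the added point is placed uniformly in $Q_x$. The resulting configuration has the uniformly integrable density $|Z\cap Q_x|/K^d$ with respect to the Poisson law.

Now move all points of $Y$ and of $Y^x$ in $Q_x$ to $x$. The resulting configurations share $q$ copies of $x$ and differ by zero or two further copies. By Lemma 4.1(b), their values of $\bar G$ differ by at most $C\sigma$. Hence $|D_x|\le C\sigma+o_P(1)$.

By (4.3), the regular points contribute at most $(C\sigma^2+o(1))|\Lambda|$ to (4.2). Thus (4.1) yields
$$\limsup_{\ell\to\infty}\ \sup_m\ \frac{\operatorname{Var}G(X)}{|\Lambda|}\le C\sigma^2 .$$
Letting $\sigma\to0$ finishes the proof. ∎

**Proof of Theorem 2.1.** Let $|\Lambda|=n$, so that $F_\Lambda(X_n)$ has the law of $n^{1/d}L_n$. Fix a large $\ell$, and divide $\Lambda$ into $m^d$ blocks with $m=\lfloor n^{1/d}/\ell\rfloor$. Their side is at least $\ell$ and tends to $\ell$. By Theorem 2.2, the Poisson variance of $G$ is at most $\varepsilon_\ell n$, where $0<\varepsilon_\ell\to0$ as $\ell\to\infty$.

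Take the samples $X_i$ nested, and let $N$ be an independent Poisson variable of mean $n$. Put $\eta=\varepsilon_\ell^{1/3}$. For large $n$, with probability at least $c\eta$, the variable $N$ lies in $[n,n+\eta\sqrt n]$ and has the parity of $n$. Since $\mathbb E\operatorname{Var}(G(X_N)\mid N)\le\eta^3n$, some $n'$ in this range and of this parity satisfies
$$\operatorname{Var}G(X_{n'})\le C\eta^2n .\tag{4.4}$$
By Lemma 4.2,
$$\mathcal W_2\big(F_\Lambda(X_n),F_\Lambda(X_{n'})\big)\le C\eta\sqrt n .\tag{4.5}$$

*The sum over blocks.* We use a standard de-Poissonization argument (Penrose, 2003, Section 2.5). Consider a Poisson process in a cube $B$ of side $\ell$, with $N_B$ points. Let $\alpha_\ell$ be the mean change in $F_B$ when a uniform point is added, and put
$$\tau_\ell^2=\ell^{-d}\operatorname{Var}(F_B-\alpha_\ell N_B).$$

The increments $R_i=S(X_{i+1})-S(X_i)$ are bounded by $C\ell$. Consider distinct $i,i'$ within $n^{2/3}$ of $n$. With probability tending to one, the two new points fall in different blocks. The numbers of earlier points in these blocks converge to independent Poisson variables of mean $\ell^d$. Hence $\mathbb ER_i\to\alpha_\ell$ and $\mathbb ER_iR_{i'}\to\alpha_\ell^2$, uniformly in this range. Expanding the square gives
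$$\mathbb E\big|S(X_{n'})-S(X_N)+\alpha_\ell(N-n')\big|^2=o(n).$$

The variable $S(X_N)-\alpha_\ell N$ is a sum of $m^d$ independent, identically distributed terms with bounded fourth moments. Their variance tends to $\ell^d\tau_\ell^2$. Therefore $(S(X_{n'})-\mathbb ES(X_{n'}))/\sqrt n$ converges in $\mathcal W_2$ to $N(0,\tau_\ell^2)$. With (4.4) and (4.5), this gives
$$\limsup_{n\to\infty}\ \mathcal W_2\Big(\frac{F_\Lambda(X_n)-\mathbb EF_\Lambda(X_n)}{\sqrt n},\,N(0,\tau_\ell^2)\Big)\le C\varepsilon_\ell^{1/3}.$$
By the triangle inequality, $\tau_\ell$ is Cauchy as $\ell\to\infty$. Call its limit $\tau$. We obtain convergence in $\mathcal W_2$ to $N(0,\tau^2)$, which includes convergence of the variance.

*Positivity of the variance.* Suppose $\tau=0$. Let $X$ be Poisson on $\Lambda$, with $N$ points. As $|\Lambda|\to\infty$,
$$\operatorname{Var}(F_\Lambda-\alpha_\ell N)\le2\big(\tau_\ell^2+\varepsilon_\ell+o(1)\big)|\Lambda| .$$
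Since $\operatorname{Var}N=|\Lambda|$, the numbers $\alpha_\ell$ converge to some $\alpha$. The variable $h=F_\Lambda-\alpha N$ then has variance $o(|\Lambda|)$.

Fix $\delta>0$ and divide $\Lambda$ into equal cells of side between $\delta$ and $2\delta$. Let $T_r$ count the ordered $r$-tuples of distinct points of $X$ that share a cell. For fixed $r$ and $\delta$, both $\mathbb ET_r$ and $\operatorname{Var}T_r$ are of order $|\Lambda|$. By the Mecke formula,
$$\operatorname{Cov}(h,T_r)=\mathbb ET_r\cdot\mathbb E\big[h(X+x_1+\dots+x_r)-h(X)\big],$$
where the $x_i$ are independent and uniform in one uniformly chosen cell. The last expectation therefore tends to zero. Subtract the cases $r=q$ and $r=q+2$. By Lemma 4.1(b), we obtain $2|\alpha|\le C\delta$. Hence $\alpha=0$, and $\operatorname{Cov}(F_\Lambda,N)=o(|\Lambda|)$.

Let $\phi(t)$ be the mean of $F_{[0,1]^d}$ under a Poisson process of intensity $t$. Differentiation and scaling give
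$$t\phi'(t)=t^{-1/d}\operatorname{Cov}(F_\Lambda,N),\qquad|\Lambda|=t .$$
So $\phi(t)=o(t^{1-1/d})$. But every edge is at least as long as the nearest-neighbor distance of each endpoint, so $\phi(t)\ge ct^{1-1/d}$ for large $t$. This contradiction shows that $\tau>0$. ∎

### 4.2 Proofs of the boundary analysis

A *segment* is the set of edges of a trail from one passage to another, including both edges of each end passage. A passage *lies in* a cube if all three of its vertices do. The first lemma bounds the cost of switching segments.

**Lemma 4.3.** *Let $\mathcal C$ be a union of $h$ edge-disjoint segments. Suppose their $2h$ end passages can be grouped in pairs, each pair lying in a cube of side $K$ that contains at least $k+1$ points. Then $|w(\mathcal C)|\le Ch^2K$. Moreover, some $k$-factor differs from $M\triangle\mathcal C$ in at most $Ch$ edges and is longer than $M$ by at most $Ch^2K$.*

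To describe a typical point, write $\omega$ for the limit pair with its labels, and define the probability measure
$$\nu(A)=\mathbb E\sum_{x\in X\cap[0,1)^d}\mathbb I_A(\omega,x).$$
Let $T_\eta$ add $\eta$, modulo one, to the first coordinate of the root $x$. It keeps all labels and all adjacencies in $M$ and $M'$.

**Lemma 4.4.** *The total variation distance between $\nu$ and its image under $T_\eta$ tends to zero as $\eta\downarrow0$.*

Attach further independent uniform labels to the sites of $\mathbb Z^d$. Define a finite measure $\mu$ like $\nu$, but summing over the passages at $x$, each with both directions of travel. Let $\varphi$ move the root to the next passage and then translate by the integer vector that returns it to $[0,1)^d$. This map is a bijection, and stationarity implies that it preserves $\mu$.

**Lemma 4.5.** *Suppose that with positive probability there are at least two trails. For each integer $s\ge10$, one can assign to every passage $p$ a finite set $\mathcal C_s(p)\subset M\triangle M'$, equivariantly under $\mathbb Z^d$, with the following properties. The constants $C_0,c_0>0$ do not depend on $s$.*

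1. *$|w(\mathcal C_s(p))|\le C_0$.*
2. *The set $\mathcal C_s(p)$ is either empty or contains both edges of $p$, and $\mu(\mathcal C_s\ne\varnothing)\ge c_0$.*
3. *$\mu(\mathcal C_s(p)\ne\mathcal C_s(p'))\le C_0/s$, where $p'$ is the passage following the root passage $p$.*
4. *The diameter of $\mathcal C_s(p)$ is at most a deterministic number depending on $s$.*
5. *The assignment depends only on the graphs, the labels, and the unit lattice cubes containing the points.*

**Proof of Theorem 3.1.** Suppose the theorem fails, and take $\mathcal C_s$ from Lemma 4.5. For the root passage $p$, put
$$O_s=w(\mathcal C_s(p)),\qquad\bar O_s=\limsup_{n\to\infty}\frac1n\sum_{i=1}^nO_s\circ\varphi^i,\qquad J_s=O_s-\bar O_s .$$
The functions $J_s$ are uniformly bounded by property 1. By the ergodic theorem, they are orthogonal in $L^2(\mu)$ to all $\varphi$-invariant functions. Property 3 gives $\|J_s\circ\varphi-J_s\|_2\to0$. Any weak limit point of $J_s$ is thus both invariant and orthogonal to the invariant functions. It follows that
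$$J_s\to0\quad\text{weakly in }L^2(\mu).\tag{4.6}$$

*Moving the root.* Each vertex has at most $k$ passages, and $T_\eta$ preserves them. So Lemma 4.4 also holds for $\mu$. Let $E_\eta$ be the set on which the image of $\mu$ under $T_\eta$ is singular with respect to $\mu$ or has density greater than two. Its image measure is at most twice the total variation distance.

Let $A_\eta$ be the event that $T_\eta$ maps the configuration outside $E_\eta$ and that the root does not wrap around. Then $\mu(A_\eta^c)\to0$, and the image of $\mu|_{A_\eta}$ is at most $2\mu$. Consequently, for each fixed $\eta$, (4.6) implies
$$\mathbb I_{A_\eta}\,(J_s\circ T_\eta-J_s)\to0\quad\text{weakly in }L^2(\mu).\tag{4.7}$$

By property 5, $T_\eta$ does not change the sets $\mathcal C_s$ as sets of edges. By properties 2 and 4, only finitely many passages have an assigned set touching the root $x$. Hence $T_\eta$ does not change $\bar O_s$.

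List the neighbors $u_1,u_2,\dots$ of $x$ in $M\triangle M'$ by their labels; there are at most $2k$ of them. Put $\epsilon_i=1$ if $xu_i\in M'$, and $\epsilon_i=-1$ otherwise. With $e_1$ the first coordinate vector, on $A_\eta$ we have
$$J_s\circ T_\eta-J_s=\sum_i\epsilon_i\,\mathbb I\{xu_i\in\mathcal C_s(p)\}\,\big(|x+\eta e_1-u_i|-|x-u_i|\big).$$
Along a subsequence of $s$, the indicators converge weakly to functions $a_i\ge0$. Property 2 gives $\int\sum_ia_i\,d\mu\ge c_0$. By (4.7), almost everywhere on $A_\eta$,
$$\sum_i\epsilon_ia_i\big(|x+\eta e_1-u_i|-|x-u_i|\big)=0 .\tag{4.8}$$

Choose $\eta_r\downarrow0$ with $\sum_r\mu(A_{\eta_r}^c)<\infty$. For almost every configuration, (4.8) holds at all but finitely many $\eta_r$. Its left side is analytic near $\eta=0$, so it vanishes identically.

Almost surely, the functions $\eta\mapsto|x+\eta e_1-u_i|$ have distinct pairs of nonreal branch points. Together with the constant function, they are therefore linearly independent. Thus every $a_i$ vanishes, a contradiction. ∎

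**Proof of Corollary 3.2.** Let $W=[0,R)^d$. With probability tending to one, $W$ contains at least $k+1$ points. If no passage lies in $W$, take $H=M$.

Otherwise, by Theorem 3.1, the finitely many passages lying in $W$ belong to one trail. Let $\mathcal C$ be the segment from the first of them to the last. Take $H$ from Lemma 4.3, with $h=1$ and $K=R$. This gives assertion 1.

If all edges of $M\cup M'$ at a point $x\in W$ stay in $W$, then all passages at $x$ are contained in $\mathcal C$. Such a point has the same neighbors in $H$ and $M'$, apart from a bounded number of exceptions. Assertion 2 now follows from (P2) and Markov's inequality. ∎

**Proof of Proposition 3.3.** Take a sequence $(m_j,\ell_j)$ with $\ell_j\to\infty$ along which the normalized expectation converges to some $a$. Let $X=Y_\sigma$, and pass to a subsequence giving a limit pair. We must show that $a=0$. In this proof, $o(\cdot)$ refers to letting $j\to\infty$ and then $R\to\infty$.

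Put $W=U+[0,R)^d$ and $I=Y\cap W$. Regard $F_\Lambda(X)$ and $S(X)$ as Lipschitz functions $f(z)$ and $\tilde f(z)$ of the unfolded positions $z=(y+\sigma g_y)_{y\in Y}$. Define the vector $u$ by
$$u_y=\nabla_y\bar G(Y)\,\mathbb I\{y\in I\}.$$
It is a function of $(Y,U)$, and $|u_y|\le2k$. Averaging over the noise and over $U$ gives
$$\mathbb E\langle\nabla f(z)-\nabla\tilde f(z),u\rangle=\mathbb E|u|^2=(a+o(1))R^d .\tag{4.9}$$
Set $\theta=R^{5/4-d}$. We bound $\mathbb E[f(z+\theta u)-f(z)]$ from both sides.

*Lower bound.* Given $(Y,U)$, the laws of $z$ and $z+tu$ are Gaussian, at total variation distance at most $t|u|/\sigma$. Also $|\langle\nabla f,u\rangle|\le C|I|$ and $|u|\le C|I|^{1/2}$. Integrating over $0\le t\le\theta$ gives
$$\mathbb E[f(z+\theta u)-f(z)]\ge\theta\,\mathbb E\langle\nabla f(z),u\rangle-C\sigma^{-1}\theta^2R^{3d/2}.\tag{4.10}$$

*Upper bound.* The factor in Corollary 3.2 involves finitely many changes, and its length satisfies a strict inequality. By Skorokhod representation, the same changes can be made to $M_j$ for large $j$. Thus, with probability $1-o(1)$, there is a factor $H$ admissible for $F_\Lambda(X)$ such that $\operatorname{len}(H)\le f(z)+CR$, and such that $H$ and $M_j'$ have the same neighbors at all but $R^{d-1/2}$ points of $X\cap W$.

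With probability $1-o(1)$, no point of $I$ is folded in $z$ or in $z+\theta u$. Outside these two events we use $|f(z+\theta u)-f(z)|\le C\theta|I|$, which contributes $\theta\,o(R^d)$ in expectation.

On these events, use $H$ as a competitor at $z+\theta u$. For vectors $b\ne0$ and $v$,
$$|b+v|\le|b|+\langle b,v\rangle/|b|+\min\big(2|v|,\,|v|^2/|b|\big).$$
Let $r_y$ be the distance from $z_y$ to the nearest other vertex. Summing over the edges of $H$ gives
$$f(z+\theta u)\le f(z)+CR+\theta\sum_{y\in I}\langle\nabla_y\operatorname{len}(H),u_y\rangle+C\theta\sum_{y\in I}\min(1,\theta/r_y).$$

In expectation, only $O(R^{d-1})$ points of $I$ are moved out of $W$ by the noise. Since $X$ is Poisson and $\theta\to0$, the last sum has expectation $o(R^d)$. Moreover, $\nabla_y\operatorname{len}(H)=\nabla_y\tilde f(z)$ whenever $z_y$ has the same neighbors in $H$ and $M_j'$. Therefore
$$\mathbb E[f(z+\theta u)-f(z)]\le\theta\,\mathbb E\langle\nabla\tilde f(z),u\rangle+CR+\theta\,o(R^d).\tag{4.11}$$

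Combine (4.9)–(4.11) and divide by $\theta R^d$. This gives
$$a\le CR^{-1/4}+C\sigma^{-1}R^{5/4-d/2}+o(1).$$
Since $d\ge3$, we conclude that $a=0$. ∎

### 4.3 Proofs of technical lemmas

Lemmas 4.1 and 4.3 rest on the following way of correcting degrees. It uses only the triangle inequality, and does not require the existing edges to be short.

**Lemma 4.6.** *Let $H$ be a simple, locally finite graph on points of $\mathbb R^d$, and let $A$ be a finite set of at least $k+1$ vertices. Suppose that all vertices outside $A$ have degree at most $k$, and that $D=\sum_{v\in A}|\deg v-k|$ is even. By changing at most $CD$ edges and adding length at most $D\operatorname{diam}A$, one obtains a simple graph with degree $k$ on $A$ and unchanged degrees elsewhere.*

**Proof.** If $\deg v>\deg u$, then $v$ has a neighbor $z\ne u$ that is not adjacent to $u$. Replacing $vz$ by $uz$ *transfers* one unit of degree from $v$ to $u$, at cost at most $|u-v|$. Say that a vertex of $A$ has a *surplus* or a *deficit* if its degree is above or below $k$. It suffices to reduce $D$ by two at cost at most $2\operatorname{diam}A$.

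If there is both a surplus and a deficit, make one transfer.

If there are only deficits, a vertex $u$ with a deficit has a non-neighbor $v\ne u$ in $A$. Add the edge $uv$. If $v$ had a deficit, we are done. Otherwise $v$ now has a surplus, and a deficit remains because $D$ was even. Transfer one unit from $v$ to a vertex with a deficit.

If there are only surpluses, delete an edge $uz$ at a vertex $u$ with a surplus. If $z$ also had a surplus, we are done. Otherwise $z$ now has degree below $k$, and some $v\in A$ still has a surplus. Transfer one unit from $v$ to $z$. The net cost is at most $|v-z|-|u-z|\le\operatorname{diam}A$. ∎

**Proof of Lemma 4.1.** Any $r$ points of $Q$ lie on a path of length at most $C\operatorname{diam}(Q)\,r^{1-1/d}$ (Few, 1955). Cut such a path through the vertices into consecutive groups of size $k+1$, merging any remainder into the last group. Each group has size $g$ with $k<g\le2k+1$ and $kg$ even, so it carries a $k$-factor. The length of this factor is at most a constant times the length of the group's part of the path. This proves the bound in (a). The Lipschitz property holds for the length of every $k$-factor, and hence for the minimum.

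For (b), let $V,V'$ be the two vertex sets. Either both contain the added corner or neither does. Start with an optimal factor of $V$, and delete any edge joining two vertices of $V\setminus V'$. Replace each remaining edge $xz$ with $x\notin V'$ by $uz$, where $u$ is one of the $q$ common points in $A$, different from $z$ and not adjacent to it. Such a point exists because all degrees stay at most $3k$. Each replacement costs at most $\operatorname{diam}A$.

Add the points of $V'\setminus V$ as isolated vertices. Now only vertices in $A$ have the wrong degree. Their total error is at most $Ck$, and it is even because $k|V'|$ is even. Lemma 4.6 gives one inequality in (b), and symmetry gives the other.

For (c), use (a) if there are fewer than $q$ common points. Otherwise the vertex sets, including any added corner, differ in at most two points. The preceding argument applies with $A=Q$. ∎

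**Proof of Lemma 4.2.** For $r\ge1$, let $\beta\sim\mathrm{Bin}(r,1/2)$ and $\beta'\sim\mathrm{Bin}(r+2,1/2)$. Each is even with probability $1/2$. The ratio $\binom{r+2}{j}/\binom rj$ increases in $j$, and $\binom{r+2}{j}/\binom r{j-2}$ decreases. So, conditionally on either parity, $\beta'$ lies stochastically between $\beta$ and $\beta+2$. The quantile coupling within each parity gives $\beta'-\beta\in\{0,2\}$.

Halve $\Lambda$, and use this coupling for the numbers of points of $X_i$ and $X_{i+2}$ in the first half. In one half the two counts agree, and there we use the same uniform points. In the other half they differ by two, and there we repeat the construction, cycling through the coordinate directions.

Let $n_t$ be the number of points of $X_i$ in the box reached after $t$ halvings. Stop when $n_t<q$, and place the two extra points uniformly in that box. The preceding box $A$ contains both extra points and at least $q$ common points. By Lemma 4.1(b), it remains to show that $\mathbb E(\operatorname{diam}A)^2\le C$.

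Put $b_t=i2^{-t}$, and call step $t$ *normal* if $|n_{t+1}-n_t/2|\le b_t^{2/3}$. This event depends only on the binomial count, not on which half is followed. If all steps before $t$ are normal, summing the errors gives $|n_t-b_t|\le8b_t^{2/3}$. For $b_t\ge C$ we then have $q\le n_t\le2b_t$. By Hoeffding's inequality, step $t$ fails to be normal with conditional probability at most $2\exp(-b_t^{1/3})$.

The probability of stopping by time $t$ is therefore at most $C\exp(-cb_t^{1/3})$. The box at time $t$ has diameter at most $Cb_t^{1/d}$. So all moments of $\operatorname{diam}A$ are bounded. ∎

**Proof of Lemma 4.3.** Trim at most one edge from each end of each segment, so that it begins and ends with an edge of $M$. Call the result $\mathcal C_1$. Then $|w(\mathcal C_1)-w(\mathcal C)|\le ChK$.

The graph $M\triangle\mathcal C_1$ is simple. It has one missing unit of degree at each of the $2h$ ends, counted with multiplicity, and the correct degree elsewhere. Merge intersecting cubes into disjoint clusters. Each cluster has diameter at most $ChK$, contains at least $k+1$ points, and has an even total deficit.

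Apply Lemma 4.6 to the clusters in turn. We obtain a $k$-factor that differs from $M\triangle\mathcal C$ in at most $Ch$ edges and is longer than $M$ by at most $w(\mathcal C)+Ch^2K$. By (P3), $w(\mathcal C)\ge-Ch^2K$. The same argument with $M$ and $M'$ exchanged gives $w(\mathcal C)\le Ch^2K$. Both assertions follow. ∎

**Proof of Lemma 4.4.** Define $\nu_j$ from the translated finite-volume configuration in the same way as $\nu$. Then $\nu_j\to\nu$ weakly. By the Mecke formula, up to a vanishing boundary error, $\nu_j$ is obtained by adding a uniform point $x\in[0,1)^d$ to $X$ and computing both optimal factors.

Let $x^*$ be $x+\eta e_1$ modulo one, which is also uniform. Suppose $x$ and $x^*$ receive the same neighbors, both in $M_j$ and in $M_j'$. Then the rest of each factor is also the same, by uniqueness. So the total variation distance between $\nu_j$ and its image is at most $o(1)$ plus the probability that a neighbor set changes.

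Condition on $X$ and $U$. In either problem, the neighbor set $A$ of $x$ minimizes
$$\psi_A(x)+c_A,\qquad\psi_A(x)=\sum_{u\in A}|x-u|,$$
where the constants $c_A$ do not depend on $x$. With probability at least $1-C/K-o(1)$, all neighbors of $x$ and $x^*$ lie within distance $K$ of the origin.

Suppose the set changes from $A$ to $A'$ and there is no wrap-around. Then $\psi_A-\psi_{A'}$ equals $c_{A'}-c_A$ somewhere between $x$ and $x^*$. On almost every line parallel to $e_1$, this difference is analytic and nonconstant, by the linear independence used in the proof of Theorem 3.1. It thus has finitely many intervals of strict monotonicity within $[0,1]^d$.

Let $\kappa$ be the total number of these intervals over all pairs $A\ne A'$ within distance $K$ of the origin. It depends only on the line and on the points of $X$ in this ball, and not on the constants $c_A$. Therefore
$$\limsup_{j\to\infty}\ \mathbb P(\text{a neighbor set changes})\le C/K+\mathbb E\min\{1,C\eta(\kappa+1)\},$$
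where $\kappa$ is almost surely finite and is computed for a Poisson process on $\mathbb R^d$.

The map $T_\eta$ is continuous at $\nu$-almost every configuration, and total variation distance is lower semicontinuous under weak convergence. So the same bound holds for the distance between $\nu$ and its image. Let $\eta\to0$ and then $K\to\infty$. ∎

**Proof of Lemma 4.5.** For a sufficiently large integer $K$, the following event has positive probability: the cube $i+[0,K)^d$ contains at least $k+1$ points and two passages belonging to different trails. At each site $i\in\mathbb Z^d$ where this occurs, use the labels to choose an ordered pair of such passages. Call it the *link* at $i$. A passage belongs to at most $K^d$ links. In this proof, constants may depend on $K$ and on the limit pair, but not on $s$.

*Thinning the links.* Use the site labels to select each link independently with probability $1/(10K^ds)$. Retain a selected link if no other selected link has a passage within $s$ steps, along a trail, of one of its two passages. There are at most $2(2s+1)K^d\le5sK^d$ competing links. So a selected link is retained with conditional probability at least $1/2$. The density of sites with a retained link therefore lies between $c/s$ and $1/s$.

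*Finding short cycles.* Form a multigraph whose vertices are the trails and whose edges are the retained links. It has no loops. We claim that almost surely each of its edges lies on a cycle of length at most $2d$, where two parallel edges count as a cycle.

Consider the retained links that lie on no such cycle. Let $\xi_n$ be their number at sites in $[0,n)^d$, and let $v_n$ be the number of trails they touch. Each of these trails is infinite, so it has an edge with exactly one endpoint in $[0,n+K)^d$. By (P2), $\mathbb Ev_n\le Cn^{d-1}$.

A graph on $v$ vertices with no cycle of length at most $2d$ has at most $2v^{1+1/d}$ edges. Otherwise it would have a subgraph of minimum degree greater than $v^{1/d}+1$, in which a ball of radius $d$ contains more than $v$ vertices. Hence
$$\xi_n\le2v_n^{1+1/d}=O_P(n^{d-1/d}).$$
Since $\xi_n\le n^d$, it follows that $\mathbb E\xi_n/n^d\to0$. By stationarity this ratio does not depend on $n$, so it is zero. This proves the claim.

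*Assigning the sets.* For each retained link, choose a cycle of length at most $2d$ through it. To do so equivariantly, fix an enumeration of the finite subsets of $\mathbb Z^d$, and take the first one that gives the sites of such a cycle relative to the site of the link.

On each trail of the cycle, take the segment between the passages of its two links. Let $\mathcal C$ be the union of these segments. They lie on distinct trails, and their end passages are paired by the links. Lemma 4.3 gives $|w(\mathcal C)|\le C$.

Discard the link if the unit lattice cubes containing the vertices of $\mathcal C$ are not all within distance $D_s$ of its site. Choose $D_s$ so large that at most half of the density of retained links is lost.

For each remaining link, one segment of $\mathcal C$ starts at the link's first passage. Its other end is more than $s$ steps away. Assign $\mathcal C_s(p)=\mathcal C$ to the first $\lfloor s/2\rfloor$ interior passages $p$ of this segment. The thinning ensures that these stretches are disjoint for different links. Assign the empty set to all other passages.

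Properties 1, 4 and 5 hold by construction. The assigned passages have density at least $(c/2s)\lfloor s/2\rfloor$, which gives property 2. The assignment changes only at the two ends of a stretch, and the stretches have density at most $1/s$. This gives property 3. ∎
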